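# The sharp rate of decay for the mass ratio of pseudo-holomorphic integral cycles of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract**: *Let $T$ be a pseudo-holomorphic integral cycle of any dimension in an almost Hermitian manifold. We prove that at a point of density $\nu$ the mass ratio in the ball of radius $r$ equals $\nu+O(r^{2/\nu})$, and that this exponent is optimal for every $\nu$, in every dimension and codimension. Nothing is assumed on the singularities or the multiplicities of the tangent cone. In the exponent, $\nu$ can be replaced by the largest density of the tangent cone away from its vertex. We also prove the $r^{2/\nu}$ estimate with a uniform constant, starting from any small scale at which the mass ratio is below $\nu+1$ by a fixed amount.*

*Primary Subject*: 53C38

*Secondary Subjects*: 49Q15, 32Q60, 32C30

## 1 Introduction

The mass ratio of a semi-calibrated cycle converges to the density as the radius tends to zero. The monotonicity formula proves this, but says nothing about the speed. A bound by a power of the radius is much stronger information: for instance, it forces the tangent cone to be unique. This paper finds the best such power, in terms of the density, for pseudo-holomorphic integral cycles.

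For two-dimensional currents, power rates were proved by White [25] for area minimizers, by Pumberger and Rivière [21] for semi-calibrated cycles, and by De Lellis, Spadaro and Spolaor [8] for almost minimizers. The work closest to ours is Bellettini's [4]. It treats pseudo-holomorphic $2$-cycles and obtains the explicit exponent $1/(3\pi(1+\varepsilon)\nu)$ at a point of density $\nu$. These cycles are now known to have isolated singularities [9], so in dimension two the local theory of branch points [17] offers another route to precise asymptotics.

Less is known in higher dimensions. Bellettini [3] proved that pseudo-holomorphic integral cycles have unique tangent cones, by an argument that gives no rate. A rate in arbitrary dimension is mentioned in [4] as being under investigation, and we know of no subsequent proof. Simon's method [22] applies to cones of multiplicity one with smooth link. Results for singular links need further hypotheses; see [16] and the discussion there. For semi-calibrated currents, Minter, Parise, Skorobogatova and Spolaor [19] prove uniqueness outside a set of zero codimension-two measure, and a power rate at flat singular points of singularity degree larger than one. For complex analytic sets a power rate is due to Blel, Demailly and Mouzali [5], but no description by holomorphic equations is available when the structure is not integrable.

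**Setting and main statements.** Let $(\mathcal M,J)$ be a smooth almost complex manifold of real dimension $2n$, with a smooth compatible metric $g$ and associated two-form $\omega$. We do not assume $d\omega=0$. Fix $1\le p\le n-1$. A *positive-$(p,p)$* (or *pseudo-holomorphic*) *integral cycle* is a locally integral $2p$-current $T$ without boundary whose tangent planes are almost everywhere $J$-invariant and carry the complex orientation. Equivalently, $T$ is semi-calibrated by $\Omega=\omega^p/p!$.

For $x_0\in\operatorname{spt}T$ set

$$\Theta(r)=\frac{M(T\llcorner B_r(x_0))}{\alpha\, r^{2p}},\qquad \nu=\lim_{r\downarrow0}\Theta(r),\tag{1}$$

where $B_r(x_0)$ is the open geodesic ball and $\alpha$ is the volume of the unit ball of $\mathbb R^{2p}$. The density $\nu$ is a positive integer. We use normal coordinates at $x_0$ and write $T_r$ for the push-forward of $T$ by $x\mapsto x/r$. Let $Y=\lim_{r\downarrow0}T_r$ be the tangent cone; its uniqueness [3] will be proved again along the way. Finally, let $\mu$ be the largest density of $Y$ at a point other than the vertex. By monotonicity $1\le\mu\le\nu$.

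**Theorem 1.1.** *Let $T$ be a positive-$(p,p)$ integral cycle in $(\mathcal M,J,g)$ and let $x_0\in\operatorname{spt}T$. There are $K,\tilde r>0$ such that*

$$-Kr^2\le\Theta(r)-\nu\le Kr^{2/\mu}\qquad\text{for }0<r<\tilde r,\tag{2}$$

$$\operatorname{dist}(x,\operatorname{spt}Y)\le K|x|^{1+1/\mu}\qquad\text{for }x\in\operatorname{spt}T,\ |x|<\tilde r.\tag{3}$$

*In particular $\Theta(r)=\nu+O(r^{2/\nu})$.*

**Theorem 1.2.** *Given $n$, $\nu$ and $\eta\in(0,1)$, there is $K=K(n,\nu,\eta)$ with the following property. For every compact subset of an almost Hermitian $2n$-manifold there is $R_0>0$ such that, if $x_0$ lies in this subset, $R\le R_0$, and $T$ is a positive-$(p,p)$ integral cycle in $B_R(x_0)$ with density $\nu$ at $x_0$ and $\Theta(R)\le\nu+1-\eta$, then for all $0<r\le R$*

$$|\Theta(r)-\nu|\le K(r/R)^{2/\nu},\tag{4}$$

$$\operatorname{dist}(x,\operatorname{spt}Y)\le K(r/R)^{1/\nu}\qquad\text{for }x\in\operatorname{spt}T_r\cap B_1,\tag{5}$$

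$$|(T_r-Y)(\psi)|\le K(r/R)^{1/\nu}\|\psi\|_{C^1}\qquad\text{for test forms $\psi$ supported in }B_1.\tag{6}$$

*Remark* 1.1 (Optimality). Let $\Gamma=\{(t^\nu,t^{\nu+1})\}\subset\mathbb C^2$. Its tangent cone is a line of multiplicity $\nu$, so $\mu=\nu$. With $s=|t|^2$ and $r^2=s^\nu+s^{\nu+1}$,

$$\Theta(r)=\frac{\nu s^\nu+(\nu+1)s^{\nu+1}}{s^\nu+s^{\nu+1}}=\nu+(1+o(1))\,r^{2/\nu},$$

and the distance to the line is $|t|^{\nu+1}\sim r^{1+1/\nu}$. By Fubini's theorem, $\Gamma\times\mathbb C^{p-1}\times\{0\}\subset\mathbb C^n$ has $\Theta(r)-\nu\sim c\,r^{2/\nu}$ with $c>0$. So the exponents in the upper bounds (2)–(5) are attained, for all $n$, $p$ and $\nu$.

The threshold $\nu+1$ is also optimal. Take a complex $p$-plane through $0$ with multiplicity $\nu$ and add a parallel plane at distance $d\ll1$. Then $\Theta(1)<\nu+1$ but $\Theta(2d)=\nu+(3/4)^p$, so (4) fails for $\eta=0$.

The proof has three steps. First we project $T$ to $\mathbb C^p$ and study the power sums of the points in the fibres. This is the classical device behind the structure theorems of King [15] and Harvey–Shiffman [13]. Here the fibres may contain points of negative multiplicity and the power sums are not holomorphic. We show that they nevertheless converge to those of $Y$ in $L^1$, at the rate $r$. Second, a mean value inequality shows that polynomials of degree $\nu$ defining $Y$ are $O(r)$ on $\operatorname{spt}T_r$. Third, we bound the excess of mass by the square of the distance to $Y$. Since $Y$ can be arbitrarily singular, we do this by solving a scalar equation near its Chow hypersurface in a Grassmannian.

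## 2 Preliminaries.

We write $J_0,g_0,\omega_0,\Omega_0$ for the standard structures of $\mathbb C^n$. Bidegrees and holomorphicity always refer to $J_0$. Open balls centred at the origin are denoted by $B_r$ in $\mathbb C^n$ and by $D_r$ in $\mathbb C^p$, and $dV$ is the volume form of $\mathbb C^p$. The measure $\|T\|$ and the unit $2p$-vector $\vec T$ are Euclidean, while $\|T\|_g$ is the mass measure for $g$.

An *$\varepsilon$-triple in $B_L$* consists of a smooth compatible pair $(J,g)$ on $B_L$ and a positive-$(p,p)$ integral cycle $T$ for $J$ with density $\nu$ at $0$. We require that the coordinates are $g$-normal at $0$, that $J(0)=J_0$, and that
$$\|J-J_0\|_{C^4(B_L)}+\|g-g_0\|_{C^4(B_L)}\le\varepsilon.$$
The situation of Section 1 takes this form after a dilation, with $\varepsilon$ as small as we like. For $r\le1$, the structures $J_r(x)=J(rx)$, $g_r(x)=g(rx)$ and the cycle $T_r$ form an $\varepsilon$-triple in $B_{L/r}$. On any fixed ball,

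$$\|J_r-J_0\|_{C^1}\le C\varepsilon r,\qquad\|g_r-g_0\|_{C^4}\le C\varepsilon r^2.\tag{7}$$

**Monotonicity and compactness.** For compactly supported vector fields $X$ one has ([8], Lemma 1.1 and Proposition 1.2)

$$\int\operatorname{div}_TX\,d\|T\|_g=T(X\lrcorner\, d\Omega).\tag{8}$$

The mean curvature is therefore bounded by $C\varepsilon$. Consequently, on a fixed ball and for small $\varepsilon$, the mass ratio at radius $s$ about any point, multiplied by $e^{C\varepsilon s}$, is nondecreasing, and the density is at least $1$ on the support ([23], §17).

Consider $\varepsilon_i$-triples with $\varepsilon_i\to0$ and locally bounded masses. By the Federer–Fleming theorem a subsequence converges to a positive-$(p,p)$ integral cycle for $J_0$. The mass measures converge, since they are obtained by testing against the semi-calibrations. By monotonicity the supports converge locally in the Hausdorff sense. By Reshetnyak's continuity theorem ([1], Theorem 2.39), the integrals $\int F(x,\vec T)\,d\|T\|$ converge for every continuous, compactly supported $F$.

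**Holomorphic cones.** We use the following classical facts; see [15] and [7], especially §§10, 11 and 15.

A positive-$(p,p)$ integral cycle for $J_0$ is a locally finite sum of analytic sets with positive integer multiplicities, and its densities are integers. If it is defined on $\mathbb C^n$ and has constant mass ratio $\nu$ at $0$, it is the cone over an algebraic cycle of degree $\nu$ in $\mathbb{CP}^{n-1}$. We then call it a *holomorphic cone of degree $\nu$*. Every tangent cone at $0$ of an $\varepsilon$-triple is of this kind.

Let $Y$ be such a cone. A complex linear map $\pi:\mathbb C^n\to\mathbb C^p$ with $\|\pi\|<1$ is *admissible* for $Y$ if $\ker\pi\cap\operatorname{spt}Y=\{0\}$. Admissible maps are open and dense among maps of norm less than one. For admissible $\pi$:

* The set $\operatorname{spt}Y\cap\pi^{-1}(z)$, counted with multiplicities, is an unordered $\nu$-tuple $y_1(z),\dots,y_\nu(z)$. It is continuous and $1$-homogeneous in $z$, and for a.e. $z$ it represents the slice $\langle Y,\pi,z\rangle$. The Jacobian of $\pi$ along $Y$ is positive $\|Y\|$-a.e.
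* If $f$ is a homogeneous holomorphic polynomial of degree $k$, so is $q^Y_f(z):=\sum_jf(y_j(z))$.
* If $\pi$ is also admissible for the tangent cone of $Y$ at a point $y$, then the number of times $y$ occurs in the tuple over $\pi y$ is the density of $Y$ at $y$.

**The mass ratio as the integral of a form.** Put $d^c=\frac i4(\bar\partial-\partial)$, so that $dd^c|x|^2=\omega_0$, and let $\vartheta=dd^c\log|x|^2$. This is the pull-back of the Fubini–Study form. At a point $x$ it equals $|x|^{-2}\omega_0(Q\,\cdot,Q\,\cdot)$, where $Q$ is the orthogonal projection onto $(\mathbb Cx)^\perp$. Define $\Theta_0(r)=\alpha^{-1}(T_r\llcorner B_1)(\Omega_0)$. The Lelong–Jensen formula reads

$$\Theta_0(r)-\Theta_0(s)=\frac1{p!\,\alpha}\big(T\llcorner(B_r\setminus B_s)\big)(\vartheta^p),\qquad0<s<r.\tag{9}$$

It uses only $\partial T=0$. Indeed, the primitive $d^c\log|x|^2\wedge\vartheta^{p-1}$ of $\vartheta^p$ restricts on $\partial B_r$ to $r^{-2p}d^c|x|^2\wedge\omega_0^{p-1}$. Stokes' theorem gives (9) for almost all radii, and left continuity gives it for all.

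**Lemma 2.1.** *Let $J$ be a linear complex structure with $|J-J_0|\le t$, and let $\xi$ be the unit $2p$-vector of a $J$-complex plane with its complex orientation. Then, with $C=C(n)$:*

(a) *$|\langle\psi,\xi\rangle|\le Ct|\psi|$ if $\psi$ has no $(p,p)$ component;*

(b) *$\langle\pi^*dV,\xi\rangle\ge-Ct$ if $\pi:\mathbb C^n\to\mathbb C^p$ is complex linear and $\|\pi\|\le1$;*

(c) *$1-Ct^2\le\langle\Omega_0,\xi\rangle\le1$;*

(d) *$\langle\vartheta^p(x),\xi\rangle\ge-Ct^2|x|^{-2p}$ for $x\ne0$.*

***proof of Lemma 2.1.*** We may assume that $t$ is small. The map $A=\frac12(I-J_0J)$ satisfies $AJ=J_0A$ and $|A-I|\le t$, so it sends the plane to a $J_0$-complex plane. Let $e_1,\dots,e_p$ be a unitary basis of the latter, and set $v_{2a-1}=A^{-1}e_a$, $v_{2a}=A^{-1}J_0e_a$. Then $\xi=(1+O(t))\,v_1\wedge\dots\wedge v_{2p}$ is within $Ct$ of $\xi_0=e_1\wedge J_0e_1\wedge\dots\wedge e_p\wedge J_0e_p$. This proves (a) and (b). It also proves (c), because $\langle\Omega_0,\cdot\rangle$ is smooth on the oriented Grassmannian and attains its maximum $1$ at $\xi_0$.

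For (d) let $|x|=1$ and choose the basis with $e_2,\dots,e_p\perp\mathbb Cx$. Then $Qe_a=e_a$ for $a\ge2$, and $Qe_1$ is Hermitian-orthogonal to these vectors. With $s=|Qe_1|$ we have $Qv_1\wedge Qv_2=Qe_1\wedge J_0Qe_1+O(st+t^2)$. Hence
$$\langle\omega_0^p,Qv_1\wedge\dots\wedge Qv_{2p}\rangle=p!\,s^2+O(st+t^2)\ge-Ct^2.\qquad\square$$

Let $\mathcal F$ be the finite set of holomorphic monomials on $\mathbb C^n$ of degrees $1,\dots,\nu$. The letter $\ell$ always denotes a complex linear form of norm one on $\mathbb C^n$.

**Lemma 2.2.** (a) *Given $v_1,\dots,v_m\in\mathbb C^n$, there is $\ell$ with $|\ell(v_j)|\ge c(n,m)|v_j|$ for all $j$, where $c(n,m)>0$.*

(b) *Let $x_1,\dots,x_\nu,y_1,\dots,y_\nu\in B_L$ and $e=\sum_{f\in\mathcal F}|\sum_jf(x_j)-\sum_jf(y_j)|$. Then $|\prod_j\ell(x_a-y_j)|\le Ce$ for all $\ell$ and $a$. Moreover, after reordering, $|x_j-y_j|\le Ce^{1/\nu}$ for all $j$. Here $C=C(n,\nu,L)$.*

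***proof of Lemma 2.2.*** (a) For small $c$, each of the sets $\{\ell:|\ell(v_j)|<c|v_j|\}$ has normalized measure less than $1/m$ in the unit sphere.

(b) By Newton's identities, the coefficients of $\prod_j(t-\ell(x_j))$ and $\prod_j(t-\ell(y_j))$ differ by at most $Ce$. Evaluation at $t=\ell(x_a)$ gives the first claim. Ostrowski's theorem ([20], Appendix A) says that the roots of two monic polynomials of degree $\nu$, with bounded roots and coefficients this close, can be paired at distance at most $Ce^{1/\nu}$. Apply it with $\ell$ chosen by (a) for the $\nu^2$ vectors $x_a-y_j$. $\square$

In particular, the polynomials $q_f^Y$, $f\in\mathcal F$, determine the cone $Y$.

## 3 Proof of the rate of decay.

To treat both theorems at once, we fix an *approximating sequence*. By this we mean $\varepsilon_i$-triples $(J^i,g^i,T^i)$ in $B_{L_i}$, with $\varepsilon_i\to0$ and $L_i\to\infty$, such that $T^i$ converges to a holomorphic cone $Y_0$ of degree $\nu$. By monotonicity, the mass ratios of $T^i$ at $0$ tend to $\nu$ uniformly on bounded intervals of radii. Hence, for any $r_i\in(0,1]$, the currents $T^i_{r_i}$ have locally bounded masses, and all their subsequential limits are holomorphic cones of degree $\nu$.

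Fix $\pi$ admissible for $Y_0$. Choose $\Lambda>1$ with $|x|<\Lambda|\pi x|$ on $\operatorname{spt}Y_0\setminus\{0\}$, and put $L=10\Lambda$. Lemmas 3.1–3.6 hold for all sufficiently large $i$. Their constants may depend on $n,\nu,Y_0,\pi$, but not on $i$, $r$ or $\ell$. We often omit the index $i$.

**Power sums.** Let $\rho_i$ be the infimum of those $\rho\in(0,1]$ for which

$$|x|\le2\Lambda|\pi x|\qquad\text{for all }x\in\operatorname{spt}T^i\text{ with }\rho\le|x|\le L.\tag{10}$$

Since the supports converge, $\rho_i\to0$. Let $r\in[\rho_i,1]$, $r>0$, and regard $T_r$ as a current in $B_{L/r}$. By (10), the part of its support lying over $D_4$ is contained in $\overline B_{8\Lambda}$. Fix a radial cut-off $\chi_0\in C_c^\infty(B_L)$ equal to $1$ on $B_{9\Lambda}$. Forms supported over a compact subset of $D_4$ will be tacitly multiplied by $\chi_0$. This does not change the action of $T_r$ on them or on their differentials.

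Set $\operatorname{Jac}=\langle\pi^*dV,\vec T_r\rangle$. For a.e. $z\in D_4$, the slice $\langle T_r,\pi,z\rangle$ is a finite sum of points, each carrying the multiplicity of $T_r$ times the sign of $\operatorname{Jac}$ ([11], 4.3.8). For $f\in\mathcal F$ of degree $k$ define $\sigma_{f,r}(z)=\langle T_r,\pi,z\rangle(f)$, abbreviated to $\sigma_r$. For $\varphi\in C_c^\infty(D_4)$ we have

$$\int\sigma_r\varphi\,dV=T_r\big(f\,\pi^*(\varphi\,dV)\big),\qquad\sigma_r(z)=r^{-k}\sigma_1(rz),\qquad\|\sigma_r\|_{L^1(D_4)}\le C.\tag{11}$$

Fix a nonzero radial function $\varphi_0\in C^\infty_c(D_1)$ with $\varphi_0\ge0$. For $u\in L^1(D_1)$ let
$$\Pi_ju=\sum_{|\beta|=j}c_\beta\Big(\int u\,\bar z^\beta\varphi_0\,dV\Big)z^\beta,\qquad c_\beta^{-1}=\int|z^\beta|^2\varphi_0\,dV.$$
If $u$ is holomorphic, $\Pi_ju$ is the term of degree $j$ in its Taylor series. Finally set
$$\tau_a=\pi^*(\partial_{\bar z_a}\lrcorner\, dV),\qquad\Xi_\beta=\sum_{a=1}^p(\bar z_a\bar z^\beta\varphi_0)(\pi x)\;df\wedge\tau_a.$$
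The forms $df\wedge\tau_a$ and $\Xi_\beta$ have bidegree $(p+1,p-1)$.

**Lemma 3.1.** *The distribution $\bar\partial\sigma_r$ is a measure on $D_4$ of total mass at most $C\varepsilon_ir$. Moreover, for $0\le j\le k+1$,*

$$r\frac d{dr}\Pi_j\sigma_r=(j-k)\,\Pi_j\sigma_r+E_j(r),\qquad E_j(r):=2\sum_{|\beta|=j}c_\beta T_r(\Xi_\beta)z^\beta,\tag{12}$$

*and $|E_j(r)|\le C\varepsilon_ir$.*

***proof of Lemma 3.1.*** For $\varphi\in C_c^\infty(D_4)$ we have $d((\varphi\circ\pi)\tau_a)=\pi^*(\partial_{\bar z_a}\varphi\,dV)$. Since $\partial T_r=0$, (11) gives

$$\langle\partial_{\bar z_a}\sigma_r,\varphi\rangle=T_r\big((\varphi\circ\pi)\,df\wedge\tau_a\big).\tag{13}$$

By (7) and Lemma 2.1(a), the right side is bounded by $C\varepsilon_ir\sup|\varphi|$. This proves the first claim and the bound on $E_j$.

Now take $\varphi=\bar z^\beta\varphi_0$ with $|\beta|=j$, and let $Z=\sum z_a\partial_{z_a}$. Then $(Z-\bar Z)\varphi=-j\varphi$. The function $m(r)=\int\sigma_r\varphi\,dV=r^{-k-2p}\int\sigma_1(z)\varphi(z/r)\,dV$ is smooth in $r$, and
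$$rm'=-(k+2p)m-\int\sigma_r\,(Z+\bar Z)\varphi\,dV=(j-k)m-2\int\sigma_r\sum_a\partial_{\bar z_a}(\bar z_a\varphi)\,dV.$$
By (13) the right side equals $(j-k)m+2T_r(\Xi_\beta)$. $\square$

**Lemma 3.2.** *For large $i$ we have $\rho_i=0$, and $T^i$ has a unique tangent cone $Y=Y^i$ at $0$. On its support $|x|\le2\Lambda|\pi x|$, and $\Pi_k\sigma_{f,r}\to q_f^Y$ as $r\to0$. Furthermore, $T^i_{r_i}\to Y_0$ for every sequence $r_i\in(0,1]$.*

***proof of Lemma 3.2.*** Take $r_i\in[\rho_i,1]$ with $r_i>0$, and let $Y'$ be a subsequential limit of $T^i_{r_i}$. The inequality $|x|\le2\Lambda|\pi x|$ passes to $\operatorname{spt}Y'\cap\{1<|x|<L\}$, hence to the whole cone. So $\pi$ is admissible for $Y'$. By (11), $\Pi_k\sigma^i_{r_i}\to q_f^{Y'}$ along the subsequence, and $\Pi_k\sigma^i_1\to q_f^{Y_0}$. Equation (12) with $j=k$ gives $|\Pi_k\sigma^i_{r_i}-\Pi_k\sigma^i_1|\le C\varepsilon_i$. Thus $q_f^{Y'}=q_f^{Y_0}$ for all $f\in\mathcal F$, and $Y'=Y_0$.

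Suppose that $\rho_i>0$ along a subsequence. By the definition of $\rho_i$, the support of $T^i_{\rho_i}$ contains a unit vector $x_i$ with $2\Lambda|\pi x_i|\le1$. We have just seen that $T^i_{\rho_i}\to Y_0$, so a limit point of $(x_i)$ contradicts the choice of $\Lambda$. Hence $\rho_i=0$ for large $i$, and the last claim follows as well.

Fix such an $i$. By (12), $\Pi_k\sigma_r$ has a limit as $r\to0$. Any tangent cone $Y$ satisfies $|x|\le2\Lambda|\pi x|$ on its support, and $q_f^Y$ equals this limit. Therefore $Y$ is unique. $\square$

From now on $0<r\le1$, and $y_j(z)$ denotes the tuple of $Y=Y^i$.

**Lemma 3.3.** *For $f\in\mathcal F$ of degree $k$,*

$$\|\sigma_{f,r}-q_f^Y\|_{L^1(D_1)}\le Cr+Cr\int_r^1\frac{|E_{k+1}(s)|}{s^2}\,ds.\tag{14}$$

***proof of Lemma 3.3.*** Write (12) as $\frac d{dr}(r^{k-j}\Pi_j\sigma_r)=r^{k-j-1}E_j(r)$, and recall that $\Pi_j\sigma_r$ is bounded. Integration from $0$ gives $|\Pi_j\sigma_r|\le Cr$ for $j<k$, and $|\Pi_k\sigma_r-q_f^Y|\le Cr$. Integration from $1$ bounds $|\Pi_{k+1}\sigma_r|$ by the right side of (14).

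It remains to estimate $\Pi^\perp\sigma_r$, where $\Pi^\perp=I-\sum_{j\le k+1}\Pi_j$. We use a Campanato-type iteration, with all norms in $L^1(D_1)$. By Lemmas 3.1 and A.1, $\sigma_r=h+v$ with $h$ holomorphic and $\|v\|\le Cr$. For $0<\theta\le\frac12$ let $S_\theta u(z)=\theta^{-k}u(\theta z)$, so that $\sigma_{\theta r}=S_\theta\sigma_r$. The function $\Pi^\perp h$ is holomorphic and vanishes to order $k+2$ at $0$. Hence
$$\|\Pi^\perp S_\theta h\|=\|S_\theta\Pi^\perp h\|\le C_0\theta^2\|\Pi^\perp h\|,$$
with $C_0$ independent of $\theta$. It follows that
$$\|\Pi^\perp\sigma_{\theta r}\|\le C_0\theta^2\|\Pi^\perp\sigma_r\|+C(\theta)r.$$
Fix $\theta$ with $C_0\theta\le\frac12$. The function $a(r)=\|\Pi^\perp\sigma_r\|/r$ is bounded on $[\theta,1]$ and satisfies $a(\theta r)\le\frac12a(r)+C$. So it is bounded on $(0,1]$. $\square$

**From the power sums to the current.** Define
$$e_r=\sum_{f\in\mathcal F}|\sigma_{f,r}-q_f^Y|,\qquad\mathcal E(r)=\int_{D_1}e_r\,dV,\qquad P_\ell(x)=\prod_{j=1}^\nu\ell\big(x-y_j(\pi x)\big).$$
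By Newton's identities, $P_\ell$ is a homogeneous holomorphic polynomial of degree $\nu$. Its coefficients are uniformly bounded, since $|y_j(z)|\le2\Lambda|z|$.

**Lemma 3.4.** *For every $\phi\in C^1_c(B_1)$ and every $\ell$,*

$$|(T_r-Y)(\phi\,\pi^*dV)|\le C\big(r+\mathcal E(r)^{1/\nu}\big)\|\phi\|_{C^1},\tag{15}$$

$$\int_{B_1}|P_\ell|\,|\operatorname{Jac}|\,d\|T_r\|\le C\big(r+\mathcal E(r)\big).\tag{16}$$

***proof of Lemma 3.4.*** By the constancy theorem, the sum of the signed multiplicities of $\langle T_r,\pi,z\rangle$ is a.e. equal to an integer independent of $z$ and $r$. Since $T^i\to Y_0$, this integer is $\nu$ for large $i$. Let $n^-(z)$ be the mass of the negative part of the slice, so that the whole slice has mass $\nu+2n^-(z)$. The area formula and Lemma 2.1(b) give
$$\int_{D_1}n^-\,dV\le\int_{B_L}\max(-\operatorname{Jac},0)\,d\|T_r\|\le Cr.$$
As $n^-$ is integer valued, the set $\mathcal B=\{z\in D_1:n^-(z)\neq0\}$ satisfies $\int_{\mathcal B}(\nu+2n^-)\,dV\le Cr$.

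Write the left sides of (15) and (16) as integrals over $z\in D_1$ of sums over the slices. The set $\mathcal B$ contributes at most $Cr\sup|\phi|$ and $Cr$ respectively. For a.e. $z\notin\mathcal B$, the slice of $T_r$ is a $\nu$-tuple $x_1,\dots,x_\nu$ of positive points in $B_L$. Lemma 2.2(b) then gives
$$\Big|\sum_j\phi(x_j)-\sum_j\phi(y_j(z))\Big|\le C\|\phi\|_{C^1}e_r(z)^{1/\nu},\qquad\sum_j|P_\ell(x_j)|\le Ce_r(z).$$
We integrate these inequalities, using Hölder's inequality for the first. $\square$

Inserting $|E_{k+1}(s)|\le Cs$ in (14) loses a logarithm. The next lemma removes it by using the invariance of $Y$ under $x\mapsto e^{it}x$.

**Lemma 3.5.** *We have $\mathcal E(r)\le Cr$. For all test forms $\psi$ supported in $B_1$,*

$$|(T_r-Y)(\psi)|\le Cr^{1/\nu}\|\psi\|_{C^1}.\tag{17}$$

***proof of Lemma 3.5.*** *Step 1: a first rate.* As $\pi$ ranges over all complex linear maps, the forms $\pi^*dV$ span the constant $(p,p)$-forms ([10], Lemma III.1.4). They depend real-polynomially on $\pi$, so the same is true when $\pi$ ranges over a nonempty open set. Choose finitely many maps, admissible for $Y_0$, whose forms are a basis. For each of them, Lemmas 3.1 and 3.3 give $\mathcal E(r)\le Cr\log(2/r)\le Cr^{1/2}$.

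Expand the $(p,p)$ part of $\psi$ in this basis and apply (15). The remaining part is annihilated by $Y$, and the action of $T_r$ on it is bounded by Lemma 2.1(a). We obtain

$$|(T_r-Y)(\psi)|\le Cr^{1/(2\nu)}\|\psi\|_{C^1}.\tag{18}$$

With a larger constant, (18) holds for $\psi$ supported in $B_L$. For $r\le1/L$ this follows by applying it at scale $Lr$, and for the other radii it follows from the mass bound.

*Step 2: cancellation.* Let $f\in\mathcal F$ have degree $k$, let $|\beta|=k+1$, and write $\Xi=\Xi_\beta$. For a $2p$-form put $J^*\Xi=\Xi(J\cdot,\dots,J\cdot)$. A complex structure has determinant $1$ on each invariant plane, so $T_r(J_r^*\Xi)=T_r(\Xi)$. On the other hand $J_0^*\Xi=-\Xi$, because of the bidegree. Taylor's formula gives

$$2T_r(\Xi)=T_r\big((J_r^*-J_0^*)\Xi\big)=r\,T_r(H\Xi)+O(r^2).\tag{19}$$

Here $H(x)=\frac d{ds}\big|_{s=0}J(sx)^*$ is an endomorphism of the space of complex-valued $2p$-covectors. It depends real-linearly on $x$, with uniformly bounded coefficients.

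We claim that $Y(H\Xi)=0$. View $\Xi$ as a covector-valued function of $x$. The coefficients of $df$ are holomorphic of degree $k-1$, the monomials $\bar z_a\bar z^\beta$ are antiholomorphic of degree $k+2$, and the cut-offs are radial. Therefore $\Xi(e^{it}x)=e^{-3it}\Xi(x)$. Real linearity gives a decomposition $H(e^{it}x)=e^{it}H'(x)+e^{-it}H''(x)$. The measure $\|Y\|$ is invariant under $x\mapsto e^{it}x$, and $\vec Y(e^{it}x)=\vec Y(x)$ because the tangent planes are complex. Thus for every $t$
$$Y(H\Xi)=e^{-2it}\,Y(H'\Xi)+e^{-4it}\,Y(H''\Xi).$$
Averaging in $t$ proves the claim.

By (18) and (19) we now have $|E_{k+1}(r)|\le Cr^{1+1/(2\nu)}$. The integral in (14) is therefore bounded, and $\mathcal E(r)\le Cr$. This applies to each admissible map, so repeating Step 1 with the improved bound proves (17). $\square$

**The distance to the tangent cone.** The weight in (16) degenerates near the branch locus of $\pi$. That region has small mass, and we absorb its contribution by iterating over scales. A similar absorption is used with the non-concentration estimates of [24].

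**Lemma 3.6.** *For every $x\in\operatorname{spt}T\cap B_1$,*

$$\prod_{j=1}^\nu|x-y_j(\pi x)|\le C|x|^{\nu+1}.\tag{20}$$

*In particular, $\operatorname{dist}(x,\operatorname{spt}Y)\le C|x|^{1+1/\nu}$.*

***proof of Lemma 3.6.*** Fix $\ell$ and let $m(r)$ be the supremum of $|P_\ell|$ on $\operatorname{spt}T_r\cap B_1$. By homogeneity and Lemma A.2,

$$m(r/2)=2^\nu\sup_{\operatorname{spt}T_r\cap B_{1/2}}|P_\ell|\le C_1\int_{B_1}|P_\ell|\,d\|T_r\|+C_1r.\tag{21}$$

The Jacobian of $\pi$ along $Y_0$ is positive a.e. We can therefore fix $\tau>0$ such that the part of $\overline B_1$ where it is at most $\tau$ has $\|Y_0\|$-measure less than $1/(4C_1)$. Then, for large $i$,
$$\|T^i_r\|\big(B_1\cap\{|\operatorname{Jac}|\le\tau\}\big)\le\frac1{4C_1}\qquad\text{for all }r\in(0,1].$$
Otherwise this would fail at radii $r_i$ along a subsequence. But $T^i_{r_i}\to Y_0$ by Lemma 3.2, and Reshetnyak's theorem would contradict the choice of $\tau$.

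Split the integral in (21) according to whether $|\operatorname{Jac}|\le\tau$ or not. By (16) and Lemma 3.5,
$$m(r/2)\le\tfrac14m(r)+Cr.$$
Since $m\le C$, iteration gives $m(r)\le Cr$. Letting $r\downarrow|x|$, we find $|P_\ell(x)|\le C|x|^{\nu+1}$ on $\operatorname{spt}T\cap B_1$, uniformly in $\ell$. For a given $x$, choose $\ell$ by Lemma 2.2(a) for the vectors $x-y_j(\pi x)$. This yields (20). $\square$

**From the distance to the mass ratio.** In view of (9), we look for a potential of $\vartheta^p$ that is quadratically small on a conical neighbourhood of $Y$. We obtain it by integration over the fibres of an incidence manifold. This is a classical operation on cycles (compare [2]); the case of hyperplanes is used for pseudo-holomorphic maps in [6].

**Lemma 3.7.** *There are $\delta_0,C>0$, depending only on $n$ and $\nu$, with the following property. For every holomorphic cone $Y$ of degree $\nu$ and every $0<\delta\le\delta_0$, there is a smooth $(p-1,p-1)$-form $\gamma$ on $\mathbb C^n\setminus\{0\}$ such that*
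$$dd^c\gamma=\vartheta^p\quad\text{on }\{\operatorname{dist}(x,\operatorname{spt}Y)\le\delta|x|\},$$
$$|\gamma|\le C\delta^2,\quad|\nabla\gamma|\le C\delta\quad\text{on }B_2\setminus B_{1/4}.$$

***proof of Lemma 3.7.*** Let $G$ be the Grassmannian of complex $(n-p)$-planes in $\mathbb C^n$, with an invariant Kähler form $\omega_G$. Its complex dimension is $N=p(n-p)$. The incidence manifold $\{([x],W):x\in W\}$ has projections $a$ to $\mathbb{CP}^{n-1}$ and $b$ to $G$. The map $a$ is a holomorphic fibre bundle with compact fibres of complex dimension $N-p$.

The operator $\mathcal R=a_*b^*$ on forms therefore lowers bidegrees by $(N-p,N-p)$, commutes with $dd^c$, and is bounded in the $C^0$ and $C^1$ norms. The value of $\mathcal R\psi$ at $[x]$ depends only on the values of $\psi$ at planes containing $x$.

The $(p,p)$-form $\mathcal R(\omega_G^N)$ is $U(n)$-invariant, hence a multiple of the $p$-th power of the Fubini–Study form. The multiple is not zero: a generic $W$ meets a fixed linear $\mathbb{CP}^p$ in exactly one point, so the integral of $\mathcal R(\omega_G^N)$ over $\mathbb{CP}^p$ is $\int_G\omega_G^N$.

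Consider the Chow hypersurface
$$\mathcal D=\{W\in G:W\cap\operatorname{spt}Y\ne\{0\}\}.$$
Suppose $x\ne0$ and $\operatorname{dist}(x,\operatorname{spt}Y)\le\delta|x|$. A unitary map within $C\delta$ of the identity sends $\mathbb Cx$ into $\operatorname{spt}Y$. So every $W$ containing $x$ lies within $C_2\delta$ of $\mathcal D$, where $C_2=C_2(n)$.

Lemma A.3 provides a function $u$ with $\Delta u=1$ on the $C_2\delta$-neighbourhood of $\mathcal D$, and with $|u|\le C\delta^2$, $|\nabla u|\le C\delta$ on $G$. Since $G$ is Kähler, $dd^c(u\,\omega_G^{N-1})=c\,\Delta u\;\omega_G^N$ with a constant $c>0$. A fixed multiple of $\mathcal R(u\,\omega_G^{N-1})$, pulled back to $\mathbb C^n\setminus\{0\}$, is the required form. $\square$

**Lemma 3.8.** *Let $T=T^i$ and $Y=Y^i$ be as above. Suppose that $\operatorname{dist}(x,\operatorname{spt}Y)\le A|x|^{1+\kappa}$ on $\operatorname{spt}T\cap B_1$, where $A\ge1$ and $0<\kappa\le1$. Then, with $C$ depending also on $A$ and $\kappa$,*
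$$-Cr^2\le\Theta(r)-\nu\le Cr^{2\kappa}\qquad\text{for }0<r\le1.$$

***proof of Lemma 3.8.*** Since $\Theta$ is bounded, we may assume that $r\le\frac12$ and $\delta:=A(2r)^\kappa\le\delta_0$. Note that $r\le\delta$. By (7) and Lemma 2.1(c), $|\Theta(r)-\Theta_0(r)|\le Cr^2$.

Fix $\chi\in C_c^\infty(B_2\setminus\overline B_{1/4})$ with $0\le\chi\le1$ and $\chi=1$ on $B_1\setminus B_{1/2}$. By (9) and Lemma 2.1(d),

$$-Cr^2\le p!\,\alpha\big(\Theta_0(r)-\Theta_0(r/2)\big)\le T_r(\chi\vartheta^p)+Cr^2.\tag{22}$$

Let $\gamma$ be given by Lemma 3.7. Then $\vartheta^p=dd^c\gamma$ on $\operatorname{spt}T_r\cap\operatorname{spt}\chi$. We use the identity
$$\chi\,dd^c\gamma=dd^c\chi\wedge\gamma+d\big(\chi\,d^c\gamma-d^c\chi\wedge\gamma\big)-\big(d\chi\wedge d^c\gamma+d^c\chi\wedge d\gamma\big).$$
The action of $T_r$ on the first term is $O(\delta^2)$, and its action on the second is zero. The last bracket equals $\frac i2(\bar\partial\chi\wedge\bar\partial\gamma-\partial\chi\wedge\partial\gamma)$. It has no $(p,p)$ component, so it contributes $O(r\delta)$ by Lemma 2.1(a). Thus (22) becomes
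$$-Cr^2\le\Theta_0(r)-\Theta_0(r/2)\le Cr^{2\kappa}.$$
We sum over the radii $2^{-j}r$, $j\ge0$, and use that $\Theta_0(s)\to\nu$ as $s\to0$. $\square$

**proof of Theorem 1.1.** Choose $R_i\downarrow0$ such that $T^i=T_{R_i}$ converges to a cone $Y_0$. Restricted to the balls of radii $R_i^{-1/2}$, these currents form an approximating sequence. They have the same tangent cones as $T$, so by Lemma 3.2 the tangent cone is unique and $Y=Y^i=Y_0$.

Let $y\in\operatorname{spt}Y\cap\partial B_1$. Choose $\pi$ admissible both for $Y$ and for the tangent cone of $Y$ at $y$. Then $y$ occurs at most $\mu$ times in the tuple over $\pi y$. By continuity of the tuple, there is an open neighbourhood $U_y$ of $y$ on which at least $\nu-\mu$ of the numbers $|w-y_j(\pi w)|$ are bounded below by a positive constant. Each of the other $\mu$ is at least $\operatorname{dist}(w,\operatorname{spt}Y)$. Hence

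$$\operatorname{dist}(w,\operatorname{spt}Y)^\mu\le C\prod_{j=1}^\nu|w-y_j(\pi w)|\qquad\text{for }w\in U_y.\tag{23}$$

Cover $\operatorname{spt}Y\cap\partial B_1$ by finitely many of the sets $U_y$. Fix $i$ so large that the preceding lemmas hold for all the corresponding projections.

If $x\in\operatorname{spt}T^i\setminus\{0\}$ is close enough to $0$, then $w=x/|x|$ lies in one of these sets, by the last claim of Lemma 3.6. By (20) and homogeneity, the right side of (23) is at most $C|x|$. Therefore $\operatorname{dist}(x,\operatorname{spt}Y)\le C|x|^{1+1/\mu}$. With a larger $C$ this holds on all of $\operatorname{spt}T^i\cap B_1$. We apply Lemma 3.8 with $\kappa=1/\mu$ and scale back, obtaining (2) and (3). $\square$

**proof of Theorem 1.2.** There are finitely many values of $p$, so we fix one. After a dilation, it suffices to find $\varepsilon$ and $K$ such that (4)–(6) hold with $R=1$ for every $\varepsilon$-triple in $B_1$ with $\Theta(1)\le\nu+1-\eta$. Suppose that this is impossible. Then there are such triples $T^i$, with $\varepsilon_i\to0$, whose best constants $K_i\in(0,\infty]$ tend to infinity.

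A subsequence converges in $B_1$ to a positive-$(p,p)$ integral cycle $T^\infty$ for $J_0$. By monotonicity and convergence of the mass measures, its density at $0$ lies in $[\nu,\nu+1-\eta]$. This density is an integer, so it equals $\nu$. Choose $t_m\downarrow0$ such that $T^\infty_{t_m}$ converges to a holomorphic cone $Y_0$ of degree $\nu$. Then choose $i_m\to\infty$ so fast that
$$T^{i_m}_{t_m}\to Y_0\qquad\text{and}\qquad K_{i_m}t_m^2\to\infty.$$

The currents $T^{i_m}_{t_m}$ form an approximating sequence. Apply Lemmas 3.5, 3.6 and 3.8, the last with $\kappa=1/\nu$. For large $m$, they show that $T^{i_m}$ satisfies (4)–(6) with $R=t_m$ and a constant independent of $m$. For $t_m\le r\le1$, the left sides of (4) and (5) are at most $C$, and that of (6) is at most $C\|\psi\|_{C^1}$. Together these bounds give $K_{i_m}\le Ct_m^{-2}$, a contradiction. $\square$

## Appendix

We prove here the three analytic lemmas used above. The first two are variants of standard estimates.

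**Approximation by holomorphic functions.**

**Lemma A.1.** *If $\sigma\in L^1(D_4)$ and $\bar\partial\sigma$ is a measure of total mass $m$, there is a holomorphic function $h$ on $D_2$ with $\|\sigma-h\|_{L^1(D_1)}\le C(p)\,m$.*

***proof of Lemma A.1.*** Let $\Phi$ be the fundamental solution of the Laplacian on $\mathbb C^p$, and set
$$v=4\sum_a\partial_{z_a}\Phi*\big((\partial_{\bar z_a}\sigma)\llcorner D_3\big).$$
Since $\nabla\Phi$ is locally integrable, $\|v\|_{L^1(D_3)}\le Cm$. The function $\sigma-v$ is harmonic in $D_3$, and so are the coefficients of $\bar\partial(\sigma-v)$. They equal their convolutions with a fixed radial mollifier, which gives $|\bar\partial(\sigma-v)|\le Cm$ on $D_2$. By Hörmander's $L^2$ estimate on the ball ([14], Theorem 4.4.2), there is $v'$ with $\bar\partial v'=\bar\partial(\sigma-v)$ and $\|v'\|_{L^2(D_2)}\le Cm$. Take $h=\sigma-v-v'$. $\square$

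**A mean value inequality.** The argument is that of Michael and Simon [18].

**Lemma A.2.** *In the setting of Section 3, every $y\in\operatorname{spt}T_r\cap B_{1/2}$ satisfies*
$$|P_\ell(y)|\le C\int_{B_1}|P_\ell|\,d\|T_r\|+Cr.$$

***proof of Lemma A.2.*** Derivatives and distances are taken for $g_r$, and $\lambda=\|T_r\|_{g_r}$. The Euclidean Hessian of $P=P_\ell$ has zero trace on $J_0$-complex planes. By (7) and the proof of Lemma 2.1, it follows that $|\operatorname{div}_T\nabla P|\le Cr$ on $B_1$. The function $h=(|P|^2+r^2)^{1/2}$ is the composition of $P$ with a smooth, convex, $1$-Lipschitz function. Hence
$$h+|\nabla h|\le C,\qquad\operatorname{div}_T\nabla h\ge-Cr.$$

Let $\rho$ be the distance from $y$. Let $\zeta$ be smooth and nonincreasing, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For $0<s\le\frac14$ put
$$X=h\,\zeta(\rho/s)\,\rho\nabla\rho+\Big(\int_\rho^\infty t\,\zeta(t/s)\,dt\Big)\nabla h.$$
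This field is supported in $\{\rho\le s\}$, a set of $\lambda$-measure at most $Cs^{2p}$, and $|X|\le Cs$. In $\operatorname{div}_TX$ the two terms containing $\nabla^Th\cdot\nabla^T\rho$ cancel. We also have $\operatorname{div}_T(\rho\nabla\rho)=2p+O(r^2\rho^2)$ and $\zeta'\le0$. Therefore
$$\operatorname{div}_TX\ge h\big[2p\,\zeta(\rho/s)+(\rho/s)\zeta'(\rho/s)\big]-Crs^2.$$
By (7) and (8), $\int\operatorname{div}_TX\,d\lambda\le Crs^{2p+1}$. So $I(s)=s^{-2p}\int h\,\zeta(\rho/s)\,d\lambda$ satisfies $I'(s)\ge-Cr$. Since the density at $y$ is at least $1$, we conclude that $c\,h(y)\le I(0^+)\le I(1/4)+Cr$. As $|P|\le h\le|P|+r$, the lemma follows. $\square$

**A Poisson equation near the Chow hypersurface.** Let $G$ and $\mathcal D$ be as in the proof of Lemma 3.7.

**Lemma A.3.** *There are $\delta_1,C>0$, depending only on $n$ and $\nu$, such that for $0<\delta\le\delta_1$ there is $u\in C^\infty(G)$ with $\Delta u=1$ on $\{\operatorname{dist}(\cdot,\mathcal D)\le\delta\}$, and with $|u|\le C\delta^2$ and $|\nabla u|\le C\delta$ on $G$.*

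***proof of Lemma A.3.*** We first show that $\mathcal D$ is uniformly porous: there is $c_0=c_0(n,\nu)>0$ such that every ball of radius $s\le c_0$ in $G$ contains a ball of radius $c_0s$ disjoint from $\mathcal D$.

The set $\mathcal D$ is the zero set of the Chow form of $Y$, which is a polynomial of degree $\nu$ in the Plücker coordinates and does not vanish identically on $G$ ([12], Chapter 3, §2). After a unitary transformation, the centre of the given ball is the origin of a standard affine chart. There $\mathcal D$ is the zero set of a nonzero polynomial of degree at most $n\nu$. By equivalence of norms, a polynomial of bounded degree with maximum modulus $1$ on the closed ball of radius $\frac12$ has bounded gradient on the unit ball. It therefore has no zero in a ball of definite radius about a maximum point. Rescaling proves the porosity.

Choose a smooth function $V$ with $0\le V\le\delta^{-2}$, equal to $0$ where $\operatorname{dist}(\cdot,\mathcal D)\le\delta$ and to $\delta^{-2}$ where $\operatorname{dist}(\cdot,\mathcal D)\ge2\delta$. For small $\delta$ we have $V\not\equiv0$. The equation
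$$-\Delta v+Vv=1$$
then has a unique smooth solution on $G$, and $v\ge0$ by the maximum principle. We claim that $\max v\le C\delta^2$ for small $\delta$, uniformly in $Y$.

If not, there are cones $Y_m$ and numbers $\delta_m\to0$ such that $M_m=\max v_m$ satisfies $M_m/\delta_m^2\to\infty$. Multiply the metric by $\delta_m^{-2}$ and take normal coordinates at a maximum point. The functions $w_m=v_m/M_m$ satisfy
$$0\le w_m\le1,\qquad w_m(0)=1,\qquad\Delta w_m=\delta_m^2V_mw_m-\delta_m^2/M_m.$$
The right side of the equation is bounded, so a subsequence converges in $C^1_{\rm loc}$ to a subharmonic function on Euclidean space. The limit has an interior maximum and is thus identically $1$. It follows that the nonnegative functions $\delta_m^2V_mw_m$ tend to zero as distributions. However, by porosity, the ball of radius $3/c_0$ contains a unit ball on which $\delta_m^2V_m=1$. This contradiction proves the claim.

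The claim gives $|\Delta v|\le C$. The interior gradient estimate on balls of radius $\delta$ then gives $|\nabla v|\le C\delta$. Take $u=-v$. $\square$
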